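\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1)}}

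\title{\bf On Soliton Resolution for the Klein--Gordon\\ Equation Coupled to a Particle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove soliton resolution for the three-dimensional Klein--Gordon field coupled to an extended relativistic particle: as $t\to\pm\infty$, every finite energy solution splits into a soliton and a free wave, up to a remainder which vanishes in the energy norm. Neither the data nor the coupling need be small, and no spatial decay is required. The result holds under the Wiener condition. For an arbitrary nonzero charge density it holds for all masses of the field outside a countable set, and an example shows that exceptional masses do occur. For dispersive data we obtain rates of convergence and prove that the scattering operator is a bijection. The proof rests on a classification of radiationless trajectories and on a linear Volterra equation for the acceleration.
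\end{abstract}

\section{Introduction}

An accelerated charge loses energy to the field it generates. One therefore expects that an isolated charge, whatever its initial state, ends up in uniform motion, dressed by a comoving field, while the rest of the field escapes as a free wave. We prove this for a real scalar field of mass $m>0$ in $\R^3$ and a particle with position $q$ and momentum $p$:
\begin{equation}\label{sys}
\begin{array}{ll}
\dot\psi=\pi,\qquad &\dot\pi=\Delta\psi-m^2\psi-\rho(x-q(t)),\\[2mm]
\dot q=p/\sqrt{1+p^2},\qquad &\dot p=\displaystyle\int\psi(x,t)\nabla\rho(x-q(t))\,dx .
\end{array}
\end{equation}
The Hamiltonian of this system is
\[
\mathcal H=\frac12\int\big(\pi^2+|\nabla\psi|^2+m^2\psi^2\big)dx+\int\psi(x)\rho(x-q)\,dx+\sqrt{1+p^2}.
\]
Throughout the paper we assume that
\begin{equation}\label{ro}
\rho\in H^2(\R^3)\ \text{ is real, radial, compactly supported, and }\rho\not\equiv0 .
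\end{equation}
We write $F=(\psi,\pi)$. For each $v\in V:=\{v\in\R^3:|v|<1\}$ and $a\in\R^3$ the system has a soliton solution $F=F_v(x-vt-a)$, $q=vt+a$. Our main result is that \emph{every} finite energy solution satisfies
\begin{equation}\label{res}
\dot q(t)\to v_\pm,\qquad
\|F(t)-F_{v_\pm}(\cdot-q(t))-W_0(t)\Psi_\pm\|_{H^1\oplus L^2}\to0,\qquad t\to\pm\infty,
\end{equation}
where $W_0(t)$ is the free Klein--Gordon group. This holds in particular under the Wiener condition
\begin{equation}\label{W}
\hat\rho(k):=(2\pi)^{-3/2}\int e^{-ikx}\rho(x)\,dx\ne0,\qquad k\in\R^3 .
\end{equation}
Without \eqref{W} it holds for all but countably many $m$, and it can fail for the remaining ones.

Earlier results cover three situations; see \cite{KKo} for a survey.

\medskip\noindent
A. \emph{Data close to a soliton.} Imaikin, Komech and Vainberg \cite{IKV} proved the soliton asymptotics for \eqref{sys} under \eqref{W}, for data close to the solitary manifold in a norm with the weight $\langle x\rangle^\beta$, $\beta>3/2$. Their remainder is $\cO(|t|^{-1/2})$. They also asked for the domain and the range of the scattering operator. Analogous local results are known for the wave and Maxwell fields \cite{IKV2,IKS2}, and for a two-dimensional Maxwell field, where the Wiener condition can be replaced by other assumptions (see \cite{Kop} and the references there).

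\medskip\noindent
B. \emph{Weak coupling.} For $\|\rho\|_{L^2}\ll1$, scattering was established by Imaikin, Komech and Markowich \cite{IKM}, and for $m=0$ in \cite{IKS}.

\medskip\noindent
C. \emph{Massless fields.} For $m=0$, Komech and Spohn \cite{KS} proved under \eqref{W} that large solutions converge to solitons in local energy seminorms; see \cite{IKMa} for the Maxwell field. Without the free wave there is no such convergence in the energy norm \cite{Im}.

\medskip
The method of C uses the strong Huygens principle, which fails for $m>0$. A massive field also has waves of every velocity in $V$, and these may accompany the particle for a long time. To our knowledge, even the relaxation $\ddot q(t)\to0$ was not known for $m>0$ outside the situations A and B. Our proof has the following steps.

\medskip
I. Since the energy is finite, every limit of the shifted trajectories $q(t_n+\cdot)-q(t_n)$, $t_n\to\infty$, is \emph{radiationless}. Limit trajectories were used in a similar way by A.~I.~Komech and A.~A.~Komech \cite{KK} for a nonlinear oscillator at a fixed position.

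II. Under \eqref{W}, a radiationless trajectory is a timelike curve carrying a measure whose Fourier transform vanishes on the mass hyperboloid. We show that such a curve is a straight line. The proof continues the radiation amplitude analytically to complex wave vectors, where it becomes the Laplace transform of an explicit function.

III. If $\hat\rho$ has zeros, we show that any other radiationless trajectory forces the corresponding frequencies to contain an infinite arithmetic progression. The last part of this argument adapts the use of Cohen's idempotent theorem by Meyer \cite{Me} and by Kolountzakis and Lagarias \cite{KL}.

IV. Subtracting the accompanying soliton, as in \cite{KKS,IKM}, gives an exact linear Volterra equation for $\ddot q$. By I--III, $\ddot q\to0$, so the kernel varies slowly and can be frozen, in the spirit of \cite{BP,IKV}. This yields $\ddot q\in L^2$, and \eqref{res} follows from momentum conservation.

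\medskip
The results are stated in Section 2, and the Volterra equation is derived in Section 3. Sections 4, 5 and 6 contain the steps I, II and III. We solve the Volterra equation in Section 7 and prove the soliton asymptotics in Section 8. Section 9 treats the scattering operator, and Section 10 the exceptional masses.

\section{Main Results}

\subsection{Existence of Dynamics}

Let $\cF=H^1(\R^3)\oplus L^2(\R^3)$ be the real Hilbert space with the norm $\|F\|_\cF^2=\int(\pi^2+|\nabla\psi|^2+m^2\psi^2)dx$. For $\beta\in\R$, let $\cF_\beta$ be the space with the norm $\|F\|_\beta=\|\langle x\rangle^\beta\psi\|_{H^1}+\|\langle x\rangle^\beta\pi\|_{L^2}$, where $\langle x\rangle=(1+x^2)^{1/2}$. The phase space is $\cE=\cF\oplus\R^3\oplus\R^3$, with the elements $Y=(F,q,p)$.

\begin{pro}[{\cite{IKM}, \cite[Proposition 2.2]{IKV}}]\label{exist}
For each $Y_0=(F_0,q_0,p_0)\in\cE$ the system \eqref{sys} has a unique solution $Y\in C(\R,\cE)$ with $Y(0)=Y_0$, and $Y(t)$ depends continuously on $Y_0$. The energy is conserved, $\sup_t\|F(t)\|_\cF<\infty$, and $\sup_t|\dot q(t)|<1$.
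\end{pro}

Rates of convergence will be obtained for the following class of data.

\begin{definition}
$\cD$ is the space of all $\Psi\in\cF$ such that for every $\ov v<1$
\[
\|(W_0(t)\Psi)(\cdot+x)\|_{-2}\le C(\Psi,\ov v)\langle t\rangle^{-3/2},\qquad t\in\R,\quad |x|\le\ov v|t| .
\]
\end{definition}

By \cite[Lemma 18.2]{IKV}, this estimate holds for $\Psi\in\cF_\beta$ with $3/2<\beta\le2$, even with the norm $\|\cdot\|_{-\beta}$ on the left. Hence $\cF_\beta\subset\cD$ for all $\beta>3/2$.

\subsection{Nonresonance Conditions and Main Results}

The function $\hat\rho$ is real, and it is an even entire function of $|k|$ of exponential type. Hence the set of uncoupled frequencies
\[
\cZ:=\{\nu>m:\ \hat\rho(k)=0\ \text{ for }\ k^2+m^2=\nu^2\}
\]
has no finite accumulation points, and $\#(\cZ\cap[0,r])\le Cr$ by Jensen's formula. We use two conditions:
\begin{align}
&\cZ\ \text{ contains no infinite arithmetic progression};\tag{N1}\label{N1}\\
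&D(\nu):=1+\frac13\int\frac{k^2\hat\rho(k)^2\,dk}{(k^2+m^2)(k^2+m^2-\nu^2)}\ne0\quad\text{for }\nu\in\cZ .\tag{N2}\label{N2}
\end{align}
The second one excludes embedded eigenvalues of the linearization at the soliton at rest. Under the Wiener condition $\cZ$ is empty, so both conditions hold.

\begin{theorem}\label{main}
Let \eqref{ro}, \eqref{N1} and \eqref{N2} hold, and let $Y_0\in\cE$ be arbitrary.

i) There exist $v_\pm\in V$ and $\Psi_\pm\in\cF$ such that \eqref{res} holds. Moreover, $\ddot q\in L^2(\R)$.

ii) If $F_0\in\cD$, then $\Psi_\pm\in\cD$, and there exist $a_\pm\in\R^3$ such that, as $t\to\pm\infty$,
\begin{gather}
|\ddot q(t)|+|\dot q(t)-v_\pm|=\cO(|t|^{-3/2}),\qquad q(t)=v_\pm t+a_\pm+\cO(|t|^{-1}),\label{qq}\\
\|F(t)-F_{v_\pm}(\cdot-v_\pm t-a_\pm)-W_0(t)\Psi_\pm\|_\cF=\cO(|t|^{-1}).\label{rr}
\end{gather}
\end{theorem}

The next theorem shows that all asymptotic states occur. In the class $\cD$ it answers the question of \cite{IKV} on the scattering operator.

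\begin{theorem}\label{compl}
Let \eqref{ro}, \eqref{N1} and \eqref{N2} hold.

i) Each of the two maps $Y_0\mapsto(v_\pm,\Psi_\pm)$ takes $\cE$ onto $V\times\cF$.

ii) Each of the two maps $Y_0\mapsto(v_\pm,a_\pm,\Psi_\pm)$ is a bijection of $\cD\times\R^3\times\R^3$ onto $V\times\R^3\times\cD$. Hence the scattering operator $(v_-,a_-,\Psi_-)\mapsto(v_+,a_+,\Psi_+)$ is a bijection of $V\times\R^3\times\cD$ onto itself.
\end{theorem}

Finally, the nonresonance conditions almost always hold, but they cannot simply be omitted.

\begin{theorem}\label{exc}
i) For every $\rho$ satisfying \eqref{ro}, the conditions \eqref{N1} and \eqref{N2} hold for all $m>0$ outside an at most countable set.

ii) For every $m>0$ there is a $\rho\in C_0^\infty(\R^3)$ satisfying \eqref{ro} for which \eqref{sys} has a periodic finite energy solution with the particle moving on a circle. This solution does not satisfy \eqref{res}.
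\end{theorem}

\begin{remarks}
i) In the statement of \cite[Theorem 2.5]{IKV} the exponents for $\dot q$ and $q$ are printed as $-2$ and $-3/2$. The proof in \cite[Section 11]{IKV} gives $-3/2$ and $-1$. These are the exponents in \eqref{qq}, and we make no claim about the printed ones. The remainder \eqref{rr} improves $\cO(|t|^{-1/2})$.

ii) The relaxation $\ddot q\to0$ needs only \eqref{N1}, see Theorem \ref{relax}. We do not know whether \eqref{N2} is necessary for \eqref{res}.
\end{remarks}

By time reversal it suffices to consider $t\to+\infty$.

\section{Equation for the Acceleration}

\subsection{Complex Form of the Dynamics}

Put $\om=\om(k)=\sqrt{k^2+m^2}$ and $\ell(t)=\langle t\rangle^{-3/2}$, and note that $\ell*\ell\le C\ell$. The map $F\mapsto u=\om\hat\psi+i\hat\pi$ is a real linear isometry of $\cF$ onto $L^2(\R^3;\C)$, whose norm we denote by $\|\cdot\|$. It takes $\cF_\beta$ onto the Sobolev space $H^\beta$ in the variable $k$, because $1/\om$ and $k/\om$ are multipliers in $H^\beta$. It takes $W_0(t)$ to multiplication by $e^{-i\om t}$. Thus $\cD$ is identified with the set of $y\in L^2$ such that for every $\ov v<1$
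\begin{equation}\label{D}
\Big|\int b\,y\,e^{ikx-i\om t}dk\Big|\le C\ell(t)\|b\|_{H^2},\qquad b\in H^2,\quad|x|\le\ov v|t| .
\end{equation}
The system \eqref{sys} becomes
\begin{equation}\label{usys}
\dot u=-i\om u-i\hat\rho\,e^{-ikq},\qquad \dot p=\Im\int g\,e^{ikq}u\,dk,\qquad g:=k\hat\rho/\om .
\end{equation}
For $v\in V$ let
\[
\Om_v=\om-k\cdot v,\qquad u_v=-\hat\rho/\Om_v,\qquad h_v=-\nabla_vu_v=k\hat\rho/\Om_v^2,\qquad p_v=v/\sqrt{1-v^2}.
\]
The soliton field $F_v$ corresponds to $u_v$. The matrix $M_v:=\partial p_v/\partial v$ is symmetric, and $M_v\ge I$.

Given a solution, set $v(t)=\dot q(t)$ and
\[
\zeta(t)=e^{ikq(t)}u(t)-u_{v(t)},\qquad w(t)=e^{i\om t-ikq(t)}\zeta(t).
\]
So $w(t)$ corresponds to $W_0(-t)[F(t)-F_{v(t)}(\cdot-q(t))]$. By \eqref{usys}, $\dot\zeta=-i\Om_v\zeta+h_v\cdot\dot v$, that is,
\begin{equation}\label{duh}
w(t)=w(T)+\int_T^te^{i\om s-ikq(s)}\,h_{v(s)}\cdot\dot v(s)\,ds .
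\end{equation}
Since $u_v$ is real, $M_v\dot v=\dot p=\Im\int g\zeta\,dk$. Substituting \eqref{duh}, we obtain the basic equation
\begin{equation}\label{vol}
M_{v(t)}\dot v(t)=f(t)+\int_T^tK(t,s)\dot v(s)\,ds,\qquad f(t)=\Im\int g\,w(T)e^{ikq(t)-i\om t}dk,
\end{equation}
valid for all $t$ and $T$, where
\[
K(t,s)=\cK\big(t-s,q(t)-q(s),v(s)\big),\qquad \cK(\tau,x,v)=\Im\int g\otimes h_v\,e^{ikx-i\om\tau}dk .
\]

By \eqref{usys}, the momentum $p+\frac12\int k\om^{-1}|u|^2dk$ is conserved. In terms of $\zeta$ and $w$ this reads
\begin{equation}\label{mom}
P(v(t))=\text{const}+\Re\int\frac{g\,\zeta(t)}{\Om_{v(t)}}\,dk-\frac12\int\frac k\om|w(t)|^2dk,\qquad P(v):=p_v+\frac12\int\frac k\om u_v^2\,dk .
\end{equation}
Hence, by \eqref{duh},
\begin{equation}\label{mom2}
P(v(t))-P(v(t'))=\Re\int\frac{g\,\zeta}{\Om_v}\,dk\,\Big|_{t'}^{t}+\int_t^{t'}\!\Re\int\frac k\om(h_v\cdot\dot v)\,\zeta\,dk\,ds .
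\end{equation}
The derivative $P'(v)=M_v+\int k\otimes k\,\hat\rho^2\om^{-1}\Om_v^{-3}dk$ is symmetric and $P'(v)\ge I$. Therefore
\begin{equation}\label{Pinj}
|P(v)-P(v')|\ge|v-v'|,\qquad v,v'\in V .
\end{equation}

\subsection{Dispersive Estimates}

Let $\cA_j$ be the space of functions $b(k)$ with $\|b\|_{\cA_j}:=\|\om^jb\|_{H^2}<\infty$. By \eqref{ro}, $g\in\cA_2$, while $u_v$, $h_v$, $g/\Om_v$ and $g/\Om_v^2$ are smooth functions of $v\in V$ with values in $\cA_3$.

\begin{lemma}\label{disp}
i) If $i,j\ge0$ and $i+j\ge3$, then for all $x$ and $t$
\begin{equation}\label{d1}
\Big|\int b\,c\,e^{ikx-i\om t}dk\Big|\le C\ell(t)\|b\|_{\cA_i}\|c\|_{\cA_j}.
\end{equation}
In particular, $\cA_3\subset\cD$.

ii) Let $q(s)$ be a continuous path on an interval $J$, and let $b_s$ be a continuous family with $\|b_s\|_{\cA_2}\le1$. Then, with a constant independent of $J$ and $q$,
\begin{equation}\label{d2}
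\Big\|\int_Je^{i\om s-ikq(s)}b_s\alpha(s)\,ds\Big\|\le C\|\alpha\|_{L^2(J)},\qquad
\Big\|\int b_s\,y\,e^{ikq(s)-i\om s}dk\Big\|_{L^2(J)}\le C\|y\| .
\end{equation}

iii) If in addition $b_s$ is bounded in $\cA_3$ and $|\alpha|\le C\ell$, then the first integral in \eqref{d2} belongs to $\cD$.
\end{lemma}

\begin{proof}
i) For $|t|\le1$ use the Cauchy--Schwarz inequality. For $|t|\ge1$ we use the standard estimate
\[
\|e^{-it\sqrt{m^2-\Delta}}\phi\|_{L^\infty(\R^3)}\le C|t|^{-3/2}\|\phi\|_{B^{5/2}_{1,1}},
\]
see \cite{Br} or \cite[Section 2.5]{NS}. Functions in $H^2$ are Fourier transforms of $L^1$ functions, hence so is $\om^{i+j}bc$. It remains to note that $(m^2-\Delta)^{-(i+j)/2}$ maps $L^1$ into $B^3_{1,\infty}\subset B^{5/2}_{1,1}$.

ii) By i), the square of the first norm is at most $C\iint\ell(s-s')|\alpha(s)||\alpha(s')|\,ds\,ds'$, and $\ell\in L^1$. The second estimate is dual to the first.

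iii) By i), the left hand side of \eqref{D} is at most $C\|b\|_{H^2}(\ell*\ell)(t)$.
\end{proof}

We record two consequences of \eqref{d1}. First,
\begin{equation}\label{Kest}
|\cK|+|\nabla_x\cK|+|\nabla_v\cK|\le C(\ov v)\,\ell(\tau),\qquad x\in\R^3,\quad|v|\le\ov v<1 .
\end{equation}
Second, approximating $y$ by functions from $C_0^\infty$, we get for each $y\in L^2$
\begin{equation}\label{weak}
\sup_{x\in\R^3}\ \sup_{\|b\|_{H^2}\le1}\Big|\int b\,y\,e^{ikx-i\om t}dk\Big|\to0,\qquad|t|\to\infty .
\end{equation}

\section{Limit Trajectories and Relaxation}

We call $q\in C^1(\R,\R^3)$ a \emph{trajectory} if $\sup|\dot q|<1$ and $\dot q$ is Lipschitz. By \eqref{d1}, the formula
\begin{equation}\label{N}
N_q(\phi)=\int_\R dt\int\phi(k)\,e^{i\om t-ikq(t)}dk,\qquad\phi\in C_0^\infty(\R^3),
\end{equation}
defines a distribution, and the inner integral is bounded by $C(\phi)\ell(t)$ for all $q$. Hence $N_q(\phi)$ is bounded uniformly in $q$, and it is continuous with respect to pointwise convergence of $q$.

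\begin{definition}
A trajectory $q$ is \emph{radiationless} if $\hat\rho N_q=0$.
\end{definition}

\begin{pro}\label{rigid}
Under \eqref{N1}, every radiationless trajectory has constant velocity.
\end{pro}

This follows from Propositions \ref{line} and \ref{prog} below.

\begin{theorem}\label{relax}
Let \eqref{ro} and \eqref{N1} hold. Then $\ddot q(t)\to0$ as $t\to\infty$ for every finite energy solution.
\end{theorem}

\begin{proof}
Since $\om g\in L^2$, the equations \eqref{usys} and Proposition \ref{exist} show that $\ddot q$ is bounded and Lipschitz. Let $t_n\to\infty$. Along a subsequence, $q_n(t):=q(t_n+t)-q(t_n)$ converges in $C^2_{\rm loc}$ to a trajectory $q_*$.

The function $e^{i\om t}u(t)$ is bounded in $L^2$, so it has a weak limit $u_\infty$ along some sequence of times tending to infinity. Its derivative is $-i\hat\rho e^{i\om t-ikq(t)}$. For $\phi\in C_0^\infty$ we therefore get
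\[
\int\phi\,e^{ikq(t_n)-i\om t_n}\big(u_\infty-u(0)\big)dk=-i\int_{-t_n}^\infty dt\int\phi\hat\rho\,e^{i\om t-ikq_n(t)}dk .
\]
The left hand side tends to zero by \eqref{weak}. The right hand side tends to $-iN_{q_*}(\hat\rho\phi)$ by dominated convergence. So $q_*$ is radiationless, and $\lim\ddot q(t_n)=\ddot q_*(0)=0$ by Proposition \ref{rigid}. As the sequence $t_n$ was arbitrary, the theorem follows.
\end{proof}

\section{Radiationless Motion of a Point Source}

The next proposition does not involve $\rho$. Under the Wiener condition it already implies Proposition \ref{rigid}.

\begin{pro}\label{line}
Let $q$ be a trajectory such that $N_q=0$ in $\R^3\setminus\{0\}$. Then $\dot q$ is constant.
\end{pro}

\begin{proof}
We may assume that $q(0)=0$, so $|q(t)|\le\ov v|t|$ with $\ov v=\sup|\dot q|<1$. For $\nu\in\C$ and $k\in\C^3$ with $\pm\Im\nu>\ov v|\Im k|$ define the holomorphic function
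\begin{equation}\label{L}
L(\nu,k)=\int_0^{\pm\infty}e^{i\nu t-ikq(t)}dt,\qquad|L(\nu,k)|\le\frac1{|\Im\nu|-\ov v|\Im k|}.
\end{equation}

\step{i} \emph{Continuation in the frequency.} Let $\kappa(\nu)=\nu\sqrt{1-m^2/\nu^2}$ for $|\nu|>m$. The difference $\kappa(\nu)-\nu$ is a power series in $1/\nu$ with real coefficients. So we can choose $\delta>0$ with $(1+\delta)\ov v<1$, and then $R>m$, such that
\[
|\kappa'(\nu)|\le1+\delta,\qquad|\Im\kappa(\nu)|\le(1+\delta)|\Im\nu|,\qquad|\nu|\ge R .
\]
For $n\in S^2$, the function $\Phi(\nu,n):=L(\nu,\kappa(\nu)n)$ is then holomorphic for $|\nu|>R$, $\Im\nu\ne0$, and $|\Phi|\le C/|\Im\nu|$.

Let $\chi\in C_0^\infty(R,\infty)$. The $\nu$-derivative of the phase $\nu t-\kappa(\nu)n\cdot q(t)$ has modulus at least $c|t|$, and its higher derivatives are $\cO(|t|)$. Two integrations by parts in $\nu$ give the majorant $C\langle t\rangle^{-2}$, which justifies the formula
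\[
\int\chi(\nu)\big[\Phi(\nu+i0,n)-\Phi(\nu-i0,n)\big]d\nu=\int_\R dt\int\chi(\nu)e^{i\nu t-i\kappa(\nu)n\cdot q(t)}d\nu .
\]
The right hand side is continuous in $n$. Its integral against any $Y\in C^\infty(S^2)$ equals $N_q(\phi)$ with $\phi=\chi(\om)Y(k/|k|)/(|k|\om)$, which is zero. Hence the jump of $\Phi$ across $(R,\infty)$ vanishes. Since $\kappa$ is odd, complex conjugation gives the same on $(-\infty,-R)$. By the distributional form of Painlev\'e's theorem \cite[Section 3.1]{H}, $\Phi(\cdot,n)$ is holomorphic in $|\nu|>R$.

Let $\nu_0$ be real, $|\nu_0|>2R$, and $r=|\nu_0|/2$. On the circle $|\nu-\nu_0|=r$ we have $|(\nu-\nu_0)^2-r^2|=2r|\Im\nu|$. The maximum principle for $((\nu-\nu_0)^2-r^2)\Phi$ gives $|\Phi|\le C/r$ on the vertical diameter. After increasing $R$ we thus have
\begin{equation}\label{Phi}
|\Phi(\nu,n)|\le C/|\nu|,\qquad|\nu|\ge R,\quad n\in S^2 .
\end{equation}

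\step{ii} \emph{Continuation in the direction.} Fix orthogonal unit vectors $e,e'\in\R^3$ and put $n(\theta)=e\cos\theta+e'\sin\theta$. Consider the Fourier coefficients
\[
\Phi_l(\nu)=\frac1{2\pi}\int_0^{2\pi}\Phi(\nu,n(\theta))e^{-il\theta}d\theta,\qquad l\in\Z .
\]
By \eqref{Phi}, the functions $\nu\Phi_l(\nu)$ are holomorphic and uniformly bounded in $|\nu|\ge R$, including infinity. Let $\Sigma=\{|\nu|\ge R,\ |\Re\nu|\le|\Im\nu|\}$. By \eqref{L} there is a $\delta_1>0$ such that, for $\nu\in\Sigma$, the function $L(\nu,\kappa(\nu)n(\theta))$ is holomorphic in $|\Im\theta|\le\delta_1$ and bounded there by $C/|\nu|$. Hence $|\nu\Phi_l(\nu)|\le Ce^{-\delta_1|l|}$ on $\Sigma$.

The set $\Sigma$ contains one half of the circle $|\nu|=R$. Seen from a point with $|\nu|\ge2R$, this half has harmonic measure at least $1/6$. As $\log|\nu\Phi_l|$ is subharmonic,
\[
|\nu\Phi_l(\nu)|\le Ce^{-\delta_1|l|/6},\qquad|\nu|\ge2R .
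\]
So $\widetilde\Phi(\nu,\theta):=\sum_l\Phi_l(\nu)e^{il\theta}$ is holomorphic and $\cO(1/|\nu|)$ for $|\nu|>2R$, $|\Im\theta|<\delta_1/7$. For $\nu\in\Sigma$ it coincides with $L(\nu,\kappa(\nu)n(\theta))$.

\step{iii} \emph{Entire functions.} Take $\theta(\nu)=i\operatorname{artanh}(m/\nu)$. This function is holomorphic and vanishes at infinity, and
\[
\kappa(\nu)\,n(\theta(\nu))=\nu e+ime' .
\]
Put $\nu=i\lambda$. For large $|\lambda|$ we have an expansion $\widetilde\Phi(i\lambda,\theta(i\lambda))=\sum_{j\ge0}b_j\lambda^{-j-1}$ with $|b_j|\le C^{j+1}$. For real $\lambda$ with $\pm\lambda$ large, the left hand side is given by \eqref{L}. In the variable $s=t-e\cdot q(t)$, which is an increasing bijection of $\R$, this gives
\[
\sum_{j\ge0}b_j\lambda^{-j-1}=\int_0^{\pm\infty}e^{-\lambda s}G_{e'}(s)\,ds,\qquad G_{e'}(s):=\frac{e^{m\,e'\cdot q(t)}}{1-e\cdot\dot q(t)} .
\]
By uniqueness of the Laplace transform, $G_{e'}(s)=\sum b_js^j/j!$ on both half-lines. So $G_{e'}$ extends to an entire function of exponential type.

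\step{iv} \emph{Conclusion.} Keep $e$ fixed and let $e'$ run over the unit circle orthogonal to $e$. Let $y(s)$ be the component of $q(t)$ orthogonal to $e$. On the real line $G_{e'}/G_{-e'}=e^{2me'\cdot y}$ and
\[
G_{e'}'/G_{e'}=A(s)+m\,e'\cdot y'(s),
\]
where $A$ does not depend on $e'$. Taking $e'=\pm e_1,\pm e_2$ for an orthonormal basis $e_1,e_2$ of $e^\perp$, we see that $A$ and $y'$ extend to meromorphic functions. The identity then holds in $\C$.

At any point, the residue of the left hand side is an integer, while that of the right hand side is continuous in $e'$. Hence it does not depend on $e'$, and all $G_{e'}$ have the same zeros with the same multiplicities. By Hadamard's factorization theorem, $G_{e'}/G_{-e'}$ is the exponential of an affine function. Therefore $y'(s)=c$ is constant, which means that
\[
\dot q(t)=e+(1-e\cdot\dot q(t))(c-e),\qquad t\in\R .
\]
Thus all values of $\dot q$ lie on one straight line through the point $e$. If $\dot q$ took two different values, the line joining them would contain every $e\in S^2$, which is impossible.
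\end{proof}

\section{Zeros of the Coupling Function}

Here we complete the proof of Proposition \ref{rigid} when $\cZ\ne\emptyset$.

\begin{pro}\label{prog}
Let $q$ be a radiationless trajectory such that $N_q$ does not vanish in $\R^3\setminus\{0\}$. Then $\cZ$ contains an infinite arithmetic progression.
\end{pro}

By the \emph{spectrum} of a tempered distribution on $\R$ we mean the support of its Fourier transform. Put $S=[-m,m]\cup\cZ\cup(-\cZ)$. A measure $\sigma$ is \emph{translation bounded} if $\sup_t|\sigma|([t,t+1])<\infty$. Near an isolated point $\nu$ of the spectrum of such a measure, $\hat\sigma$ is a multiple of $\delta_\nu$, since the convolutions of $\sigma$ with Schwartz functions are bounded. We need two lemmas.

\begin{lemma}\label{gap}
There is an $L_0>0$ such that the support of every nonzero translation bounded measure with spectrum in $S$ meets every interval of length $L_0$.
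\end{lemma}

\begin{proof}
The value of $\hat\rho$ at $k^2=\nu^2-m^2$ is a nonzero entire function of $\nu$ of exponential type, bounded on $\R$. Multiply it by the Fourier transform of a nonzero test function. By the Paley--Wiener theorem we obtain a nonzero $\chi\in C_0^\infty(\R)$ with $\hat\chi=0$ on $\pm\cZ$. Choose $L_0$ with $\operatorname{supp}\chi\subset[-L_0/4,L_0/4]$.

Let $\sigma$ have spectrum in $S$ and vanish on $(0,L_0)$. The function $\chi*\sigma$ has spectrum in $[-m,m]$, so it is entire. It vanishes on $(L_0/4,3L_0/4)$, hence everywhere. Let $\sigma_\pm$ be the parts of $\sigma$ on the two sides of the gap. The functions $\chi*\sigma_\pm$ have disjoint supports, so both vanish. Taking Laplace transforms, we get $\sigma_\pm=0$.
\end{proof}

\begin{lemma}\label{idem}
Let $y\in C^1(\R,\R)$ be nonconstant with $|y'|\le1$. Assume that the indicator of $\{t:y(t)>c\}$ has spectrum in $S$ for every $c$. Then $\cZ$ contains an infinite arithmetic progression.
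\end{lemma}

\begin{proof}
Let $n_c(T)$ be the number of solutions of $y(t)=c$ in $[-T,T]$. Then $\int n_c(T)\,dc=\int_{-T}^T|y'|\,dt\le2T$. By Fatou's lemma and Sard's theorem, we can fix a regular value $c$ in the range of $y$ with $\liminf_{T\to\infty}n_c(T)/T<\infty$. Let $\iota$ be the indicator of $\{y>c\}$. Its jump function $j(t)=\iota(t+0)-\iota(t-0)$ takes the values $0,\pm1$. The support of $j$ is nonempty and locally finite, and $\iota'=\sum_tj(t)\delta_t$.

Write $\iota=\eta*\iota+\sum_{\nu\in\pm\cZ}c_\nu e^{i\nu t}$. Here $\eta$ is a Schwartz function whose Fourier multiplier equals $1$ near $[-m,m]$ and $0$ near $\pm\cZ$, and the sum is understood as a locally finite sum in Fourier space. Since $c_\nu=\lim(2T)^{-1}\int_{-T}^T\iota e^{-i\nu t}dt$, integration by parts gives $|\nu c_\nu|\le C$.

Let $\vartheta$ be a Schwartz function with $\vartheta(0)=1$ and spectrum in $[-1,1]$, and put $\vartheta_r(t)=\vartheta(rt)$. By dominated convergence, $\vartheta_r'*\iota\to j$ pointwise as $r\to\infty$. The contribution of $\eta*\iota$ is $\cO(1/r)$. The rest is a trigonometric polynomial with at most $Cr$ coefficients, each of size $\cO(1/r)$. Thus $j$ is a pointwise limit of trigonometric polynomials whose coefficients are bounded in $l^1$. By weak compactness, $j$ is the Fourier--Stieltjes transform of a finite measure on the Bohr compactification of $\R$. The same is then true of the indicators $(j^2\pm j)/2$.

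By Cohen's idempotent theorem \cite{Co}, the sets $\{j=\pm1\}$ belong to the Boolean algebra generated by the cosets of subgroups of $\R$. By Rosenthal's theorem \cite{Ro} (see also \cite{KL}), a discrete set in this algebra differs by a finite set from a finite union of progressions $\alpha\Z+\beta$, $\alpha>0$. So $\iota'$ is a finite linear combination of Dirac combs and Dirac measures. Group the combs with commensurable periods and apply the Poisson summation formula:
\[
\widehat{\iota'}=\sum_{i=1}^{i_0}\sum_{n\in\Z}Q_i(n)\,\delta_{n\lambda_i}+Q_0(\nu)\,d\nu .
\]
Here the $\lambda_i>0$ are pairwise incommensurable and all $Q_i$ are finite exponential sums. The support lies in $S$, so $Q_0=0$. Hence some $Q_i$ does not vanish identically on $\Z$, and then $Q_i(n)\ne0$ for infinitely many $n>0$. By the Skolem--Mahler--Lech theorem \cite{Le}, the set $\{n>0:Q_i(n)=0\}$ is eventually periodic. So $Q_i(n)\ne0$ along an infinite progression, and for large $n$ in this progression $n\lambda_i\in\cZ$.
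\end{proof}

\begin{proof}[Proof of Proposition \ref{prog}]
\step{i} \emph{The trajectory is bounded.} Since $\hat\rho N_q=0$, there are $\nu_0\in\cZ$ and a test function $\phi$, supported in a thin shell around the sphere $\om=\nu_0$, with $N_q(\phi)\ne0$. In this shell $(\om-\nu_0)^rN_q=0$, where $r$ is the order of the zero of $\hat\rho$. Hence
\[
e^{i\nu_0\tau}N_{q(\tau+\cdot)}(\phi)=N_q\big(\phi\,e^{-i(\om-\nu_0)\tau}\big)
\]
is a polynomial in $\tau$. It is bounded, so it is constant, and
\begin{equation}\label{mono}
|N_{q(\tau+\cdot)}(\phi)|=|N_q(\phi)|>0,\qquad\tau\in\R .
\end{equation}
If $|q(\tau_n)|\to\infty$, then $|q(\tau_n+t)|\to\infty$ for each $t$. The Riemann--Lebesgue lemma and dominated convergence in \eqref{N} would give $N_{q(\tau_n+\cdot)}(\phi)\to0$, contrary to \eqref{mono}. So $q$ is bounded.

The closure of the set of time shifts of $q$ in $C^1_{\rm loc}$ is therefore compact. Its elements are radiationless. They are nonconstant by \eqref{mono}, since $N$ vanishes for a constant trajectory. We replace $q$ by an element of a minimal closed shift invariant subset of this closure. Then $q$ is a limit of shifts of each limit of its own shifts.

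\step{ii} \emph{The retarded field.} Let $\Gamma$ be the closure of $q(\R)$, and let $O$ be the unbounded component of $\R^3\setminus\Gamma$. The retarded fundamental solution of $\partial_t^2-\Delta+m^2$ is
\[
E(t,x)=\frac{\delta(t-|x|)}{4\pi|x|}-\frac m{4\pi}\,\mathbf 1_{t>|x|}\,\frac{J_1(m\sqrt{t^2-x^2})}{\sqrt{t^2-x^2}} .
\]
For bounded $x$ the second term is $\cO(\ell(t))$. The field $\varphi(t,x)=\int E(t-s,x-q(s))\,ds$ solves $(\partial_t^2-\Delta+m^2)\varphi=\delta(x-q(t))$. At the retarded time $t'=t-|x-q(t')|$, the distance $|x-q(t')|$ is comparable to $|x-q(t)|$. Hence, for $x$ in a bounded set,
\begin{equation}\label{LW}
\frac c{|x-q(t)|}-C\le\varphi(t,x)\le\frac C{|x-q(t)|}+C .
\end{equation}

We claim that \emph{$\varphi(\cdot,x)$ has spectrum in $S$ for every $x\in O$.} As $\varphi$ is real, it suffices to show that for $\chi\in C_0^\infty((m,\infty)\setminus\cZ)$ the function
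\[
U(x):=\int\varphi(t,x)\Big(\int\chi(\nu)e^{i\nu t}d\nu\Big)dt=\int ds\int\chi(\nu)e^{i\nu s}\frac{e^{i\kappa(\nu)|x-q(s)|}}{4\pi|x-q(s)|}\,d\nu
\]
vanishes in $O$. Two integrations by parts in $\nu$ show that $U$ is real analytic outside $\Gamma$. So we may take $|x|>R_0:=\sup|q|$. For $|y|\le R_0$, the addition theorem for the Helmholtz kernel reads
\[
\frac{e^{i\kappa|x-y|}}{4\pi|x-y|}=\frac{i\kappa}{(4\pi)^2}\sum_{l\ge0}(2l+1)i^lh^{(1)}_l(\kappa|x|)\int_{S^2}P_l\Big(\frac{n\cdot x}{|x|}\Big)e^{-i\kappa n\cdot y}dn ,
\]
with the spherical Hankel functions $h_l^{(1)}$ and the Legendre polynomials $P_l$. The series converges uniformly in $y$ and locally uniformly in complex $\kappa\ne0$, hence together with its $\kappa$-derivatives. After the same integrations by parts we may therefore substitute it into $U$ term by term. Each term has the form $N_q(\phi_l)$, where $\phi_l\in C_0^\infty$ is supported away from the zeros of $\hat\rho$. So each term vanishes, which proves the claim.

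\step{iii} \emph{The set $O$ has full measure.} Let $x_*\in\partial O\subset\Gamma$, and let $x_n\in O$, $x_n\to x_*$. Put $\mu_n=\sup_t\int_t^{t+1}|\varphi(s,x_n)|\,ds$. By \eqref{LW}, $\mu_n<\infty$. Since $q$ is Lipschitz and $\operatorname{dist}(x_n,\Gamma)\to0$, the lower bound in \eqref{LW} gives $\mu_n\to\infty$. Choose $t_n$ for which the integral exceeds $\mu_n/2$. Along a subsequence, $q(t_n+\cdot)\to\tilde q$ in $C^1_{\rm loc}$, and $\varphi(t_n+\cdot,x_n)/\mu_n$ converges weakly to a translation bounded measure $\sigma$ with spectrum in $S$. By \eqref{LW}, $\sigma\ge0$, $\sigma([0,1])\ge1/2$, and $\sigma$ is supported in $\{t:\tilde q(t)=x_*\}$.

By Lemma \ref{gap}, $\tilde q$ visits $x_*$ in every closed interval of length $L_0$. So does $q$, being a limit of shifts of $\tilde q$. Thus $\partial O$ is contained in the Lipschitz arc $\gamma=q([0,L_0])$. The set $\R^3\setminus\gamma$ is connected, because almost every ray issuing from a point of this set misses $\gamma$. It contains $O$ and no point of $\partial O$. Hence $O=\R^3\setminus\gamma$.

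\step{iv} For $H\in C_0^\infty(\R^3)$ we have
\[
H(q(t))=(\partial_t^2+m^2)\int\varphi(t,x)H(x)\,dx-\int\varphi(t,x)\Delta H(x)\,dx .
\]
By Steps ii) and iii), \eqref{LW} and Fubini's theorem, $H(q(t))$ has spectrum in $S$. Taking bounded pointwise limits, we obtain the same for the indicator of $\{t:e\cdot q(t)>c\}$, for all $e\in S^2$ and $c\in\R$. Choose $e$ such that $e\cdot q$ is nonconstant, and apply Lemma \ref{idem}.
\end{proof}

\section{Frozen Form of the Volterra Equation}

From now on, until Section 10, we assume \eqref{N1} and \eqref{N2}. For uniform motion with velocity $v$, the kernel $K(t,s)$ becomes $K_v(t-s)$, where
\[
K_v(\tau)=\cK(\tau,v\tau,v)=-\int g\otimes h_v\,\sin(\Om_v\tau)\,dk .
\]
Let $\widetilde K_v(\lambda)=\int_0^\infty e^{-\lambda\tau}K_v(\tau)\,d\tau$. By \eqref{Kest}, this function is continuous in $\Re\lambda\ge0$.

\begin{lemma}\label{symb}
The matrix $\cM_v(\lambda)=M_v-\widetilde K_v(\lambda)$ is invertible for all $v\in V$ and $\Re\lambda\ge0$.
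\end{lemma}

\begin{proof}
For $\Re\lambda>0$ and $\xi\in\C^3\setminus\{0\}$,
\begin{equation}\label{form}
\ov\xi\cdot\cM_v(\lambda)\xi=\ov\xi\cdot M_v\xi+\int\frac{|k\cdot\xi|^2\hat\rho^2\,dk}{\om\,\Om_v(\Om_v^2+\lambda^2)} .
\end{equation}
This is positive for real $\lambda$ and has a nonzero imaginary part otherwise.

Now let $\lambda=i\nu+0$. The only critical value of $\Om_v$ is its minimum $\mu=m\sqrt{1-v^2}$. For $|\nu|<\mu$ the form \eqref{form} is at least $|\xi|^2$, and by continuity this extends to $|\nu|=\mu$. For $|\nu|>\mu$, as in \cite[Lemma 15.3]{IKV}, the Plemelj formula shows that its imaginary part equals
\[
-\frac\pi{2\nu|\nu|}\int_{\Om_v=|\nu|}\frac{|k\cdot\xi|^2\hat\rho^2}{\om\,|\nabla\Om_v|}\,dS .
\]
On the ellipsoid $\Om_v=|\nu|$ we have $\om=|\nu|+k\cdot v$. If $v\ne0$, the zeros of $\hat\rho$ on it lie in finitely many planes, so the integral is positive. It is also positive if $v=0$ and $|\nu|\notin\cZ$. Finally, if $v=0$ and $|\nu|\in\cZ$, dominated convergence gives $\cM_0(i\nu)=D(|\nu|)I$, which is invertible by \eqref{N2}.
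\end{proof}

In the rest of this section, convolutions are taken on the half-line.

\begin{lemma}\label{resol}
Let $A_v=M_v^{-1}K_v$. There is a matrix function $R_v$ with $\delta+R_v=(\delta-A_v)^{-1}$ in the sense of convolution, and $|R_v(\tau)|\le C(\ov v)\ell(\tau)$ for $|v|\le\ov v<1$.
\end{lemma}

\begin{proof}
By the Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}, a matrix kernel $A\in L^1(0,\infty)$ has such a resolvent in $L^1(0,\infty)$ if $\det(I-\widetilde A(\lambda))\ne0$ for $\Re\lambda\ge0$. So $R_v\in L^1$ by Lemma \ref{symb}. The map $v\mapsto A_v\in L^1$ is continuous by \eqref{Kest}, and inversion is continuous in a Banach algebra. Hence $\|R_v\|_{L^1}\le C(\ov v)$, and $R_v=A_v+A_v*R_v$ is bounded.

Multiplication by $\tau$ is a derivation for convolution, so
\[
\tau R_v=(\delta+R_v)*(\tau A_v)*(\delta+R_v),\qquad|\tau A_v|\le C\langle\tau\rangle^{-1/2}.
\]
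This first gives $|R_v|\le C\langle\tau\rangle^{-1}$. Together with $R_v\in L^1$, this bound implies $|R_v|*\langle\tau\rangle^{-1/2}\le C\langle\tau\rangle^{-1/2}$, as one sees by splitting the integral at $\tau/2$. The same identity now gives $|\tau R_v|\le C\langle\tau\rangle^{-1/2}$.
\end{proof}

\begin{pro}\label{key}
For each $\ov v<1$ there are $\ve>0$ and $C$ with the following property. Let $q\in C^2[T,T']$ be any path with $|\dot q|\le\ov v$ and $|\ddot q|\le\ve$. Put $v=\dot q$, and let $K$ be defined as in \eqref{vol}. If $\alpha$ and $f$ are continuous and
\[
M_{v(t)}\alpha(t)=f(t)+\int_T^tK(t,s)\alpha(s)\,ds,\qquad T\le t\le T',
\]
then
\begin{equation}\label{est}
|\alpha(t)|\le C|f(t)|+C\int_T^t\ell(t-s)|f(s)|\,ds .
\end{equation}
If the integral in the equation is $\int_{T'}^t$ instead, then \eqref{est} holds with $\int_t^{T'}$.
\end{pro}

\begin{proof}
Fix $t$ and put $v_0=v(t)$. For $T\le s\le t$ write the equation as
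\[
M_{v_0}\alpha(s)-\int_T^sK_{v_0}(s-r)\alpha(r)\,dr=f(s)+(M_{v_0}-M_{v(s)})\alpha(s)+\int_T^s\big[K(s,r)-K_{v_0}(s-r)\big]\alpha(r)\,dr .
\]
For $r\le s\le t$ we have $|v(r)-v_0|\le\ve(t-r)$ and $|q(s)-q(r)-v_0(s-r)|\le\ve(t-r)^2$. Put $\epsilon(\tau)=\min(1,\ve\langle\tau\rangle^2)$. By \eqref{Kest},
\[
|K(s,r)-K_{v_0}(s-r)|\le C\ell(s-r)\epsilon(t-r),\qquad|M_{v_0}-M_{v(s)}|\le C\epsilon(t-s),
\]
and the last difference vanishes at $s=t$. Invert the left hand side by Lemma \ref{resol} and evaluate at $s=t$. Extending $\alpha$ and $f$ by zero to the left of $T$, we obtain
\[
|\alpha|\le C|f|+C\ell*|f|+B*|\alpha|,\qquad B:=C\ell\epsilon ,
\]
where the constants do not depend on $t$ or $\ve$.

By dominated convergence, $\|B\|_{L^1}\le1/2$ for small $\ve$. If $\tau=\tau_1+\dots+\tau_n$ with $\tau_j\ge0$, then some $\tau_j\ge\tau/n$. Hence $B^{*n}\le Cn^{5/2}2^{-n}\ell$, and $\sum_{n\ge1}B^{*n}\le C\ell$. Iterating the inequality for $|\alpha|$ gives \eqref{est}.

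The backward equation reduces to the forward one for the path $-q(-t)$, since $\cK(-\tau,-x,v)=-\cK(\tau,x,v)$.
\end{proof}

\section{Soliton Asymptotics}

Here we prove Theorem \ref{main}. Let $\ov v=\sup|\dot q|<1$. By Theorem \ref{relax} we can fix $T>0$ such that $|\ddot q|\le\ve$ on $[T,\infty)$. Then \eqref{est} applies to the equation \eqref{vol}, with $\alpha=\dot v$.

\medskip\noindent
{\bf Finite energy data.} By \eqref{d2}, $f\in L^2(T,\infty)$. Hence $\dot v\in L^2(T,\infty)$ by \eqref{est}. Now \eqref{duh} and \eqref{d2} show that $w(t)$ has a limit $w_+$ in $L^2$, and
\begin{equation}\label{wconv}
\|w(t)-w_+\|\le C\|\dot v\|_{L^2(t,\infty)} .
\end{equation}
The last term in \eqref{mom} therefore converges, and the middle term tends to zero by \eqref{weak} and \eqref{wconv}. So $P(v(t))$ converges, and $v(t)\to v_+\in V$ by \eqref{Pinj}. Let $\Psi_+\in\cF$ correspond to $w_+$. Since $W_0(t)$ is isometric and $u_{v(t)}\to u_{v_+}$ in $L^2$, we obtain \eqref{res}. This proves part i).

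\medskip\noindent
{\bf Data in $\cD$.} If $F_0\in\cD$, then $w(0)=u(0)-u_{v(0)}e^{-ikq(0)}\in\cD$, and $w(T)\in\cD$ by Lemma \ref{disp} iii). For large $t$ the point $q(t)$ lies in a cone $|x|\le\ov v_1t$ with $\ov v_1<1$. Hence $|f|\le C\ell$ by \eqref{D}, and $|\dot v|\le C\ell$ by \eqref{est}. It follows that $w_+\in\cD$, and \eqref{duh}, \eqref{D} and \eqref{d1} give
\begin{equation}\label{loc}
|\dot v(t)|+\|\zeta(t)\|_{H^{-2}}\le C\ell(t),\qquad t\ge T .
\end{equation}
Letting $t'\to\infty$ in \eqref{mom2}, we find
\begin{equation}\label{mom3}
P(v(t))-P(v_+)=\Re\int\frac{g\,\zeta(t)}{\Om_{v(t)}}\,dk+\cO(t^{-2}).
\end{equation}
In particular, $v(t)-v_+=\cO(t^{-3/2})$ by \eqref{Pinj}.

To integrate \eqref{mom3}, we use the equation $\dot\zeta=-i\Om_v\zeta+h_v\cdot\dot v$, whose last term is real. By \eqref{loc},
\[
\frac d{dt}\Im\int\frac{g\,\zeta}{\Om_v^2}\,dk=-\Re\int\frac{g\,\zeta}{\Om_v}\,dk+\cO(t^{-3}).
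\]
Thus $P'(v_+)(v(t)-v_+)$ is the derivative of a function of order $t^{-3/2}$, plus $\cO(t^{-2})$. Integration gives $q(t)=v_+t+a_++\cO(t^{-1})$, and \eqref{qq} is proved. Finally, the right hand side of \eqref{wconv} is $\cO(t^{-1})$, and
\[
\|u_{v(t)}e^{-ikq(t)}-u_{v_+}e^{-ik(v_+t+a_+)}\|\le C|v(t)-v_+|+C|q(t)-v_+t-a_+|=\cO(t^{-1}).
\]
This gives \eqref{rr}.\qed

\section{The Scattering Operator}

Here we prove Theorem \ref{compl}. Fix $v_+\in V$, $w_+\in L^2$ and $\ov v\in(|v_+|,1)$, and take $\ve$ from Proposition \ref{key}.

\step{i} \emph{Uniform estimates.} For $n\in\mathbb N$ and $x\in\R^3$, consider the solution with
\[
q(n)=x,\qquad v(n)=v_+,\qquad w(n)=w_+ .
\]
It satisfies \eqref{vol} with the base point $n$ and with $f(t)=\Im\int g\,w_+e^{ikq(t)-i\om t}dk$. We denote by $o(t)$ various decreasing functions which tend to zero as $t\to\infty$ and do not depend on $n$ or $x$. Approximating $w_+$ by functions from $C_0^\infty$ and using \eqref{d1} and \eqref{d2}, we get $|f(t)|+\|f\|_{L^2(t,n)}\le o(t)$ for $0\le t\le n$.

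Suppose that $|v|\le\ov v$ and $|\dot v|\le\ve$ on $[t,n]$. The backward form of \eqref{est} gives $|\dot v(t)|+\|\dot v\|_{L^2(t,n)}\le o(t)$. Then \eqref{duh} and \eqref{d2} estimate $w(t)-w_+$, and \eqref{mom}, \eqref{weak} and \eqref{Pinj} estimate $v(t)-v_+$. Altogether,
\begin{equation}\label{unif}
|\dot v(t)|+\|w(t)-w_+\|+|v(t)-v_+|\le o(t).
\end{equation}
At $t=n$ we have $v=v_+$ and $|\dot v|\le|f(n)|<\ve$ for large $n$. By continuity, \eqref{unif} holds on $[T,n]$, where $T$ is large and independent of $n$ and $x$.

\step{ii} \emph{Existence.} The map $x\mapsto q(T)$ is continuous and $|q(T)-x|\le n$. By Brouwer's theorem we can choose $x=x_n$ with $q(T)=0$. Denote the corresponding solution by $(u_n,q_n)$. Along a subsequence, $q_n\to q$ in $C^1_{\rm loc}[T,\infty)$ and $u_n(T)$ converges weakly in $L^2$. By the integrated form of the first equation in \eqref{usys}, $u_n(t)$ converges weakly for each $t\ge T$, and the limit solves that equation. Since $ge^{ikq_n(t)}$ converges strongly, we can also pass to the limit in the integrated form of the second equation. The limit is a finite energy solution, and it satisfies $\|w(t)-w_+\|+|v(t)-v_+|\le o(t)$. This proves part i).

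Now let $w_+\in\cD$ and $a_+\in\R^3$, and choose $x_n=v_+n+a_+$ instead. Increase $T$ so that $|v_+t+a_+|+1\le\ov vt$ for $t\ge T$. As long as $|q(s)-v_+s-a_+|\le1$ on $[t,n]$, the estimate \eqref{D} gives $|f|\le C\ell$ there. As in Section 8, we get \eqref{loc} on $[t,n]$, and then $|v-v_+|\le C\ell$ by \eqref{mom2} with $t'=n$. Hence
\[
|q(t)-v_+t-a_+|\le Ct^{-1/2},
\]
with $C$ independent of $n$ and $T$. For large $T$, this bound holds on all of $[T,n]$ by continuity. The limit solution thus has the asymptotic data $(v_+,a_+,w_+)$ and satisfies $|\dot v|\le C\ell$ for $t\ge0$. By \eqref{duh} and Lemma \ref{disp} iii), its initial field belongs to $\cD$.

\step{iii} \emph{Uniqueness.} Consider two solutions with initial fields in $\cD$ and with the same $(v_+,a_+,w_+)$. We denote the difference of their values of any quantity by $[\,\cdot\,]$, and put
\[
d=\sup_{t\ge T}\big(|[q](t)|+|[v](t)|\big)<\infty .
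\]
Below, $T$ is large and the constants do not depend on $T$. Both solutions satisfy \eqref{loc}. They also satisfy \eqref{duh} and \eqref{vol} with the base point $+\infty$ and with $w(+\infty)=w_+$.

Since $k_jg\in H^2$, the estimate \eqref{D} and the mean value theorem give $|[f]|\le Cd\,\ell(t)$. By \eqref{Kest}, $|[K]|\le Cd\,\ell(t-s)$, and clearly $|[M_v]|\le Cd$. So $[\dot v]$ satisfies the backward Volterra equation along the first trajectory, with a free term bounded by $Cd\,\ell(t)$. Apply Proposition \ref{key} on $[T,T']$, including the integral over $(T',\infty)$ in the free term. This integral tends to zero uniformly as $T'\to\infty$, and we obtain $|[\dot v]|\le Cd\,\ell(t)$.

In the same way, \eqref{duh}, \eqref{D} and \eqref{d1} give
\[
\Big|\int b\,[\zeta](t)\,dk\Big|\le Cd\,\ell(t)\|b\|_{\cA_1},\qquad t\ge T .
\]
Subtract the two identities \eqref{mom2} with $t'=\infty$, and use these bounds together with \eqref{loc} and \eqref{Pinj}. This yields $|[v](t)|\le Cd\,\ell(t)$. Since $[q](t)\to0$, integration gives $|[q](t)|\le Cd\,t^{-1/2}$. Thus $d\le CT^{-1/2}d$, so $d=0$ for large $T$. By \eqref{duh} the fields coincide as well. This proves part ii).\qed

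\section{Exceptional Masses}

Here we prove Theorem \ref{exc}.

\medskip\noindent
{\bf Countability.} The positive zeros of $\hat\rho$, as a function of $|k|$, form an at most countable set which does not depend on $m$. If \eqref{N1} fails, then three of them satisfy $\kappa_j^2=(\nu_0+j\Delta)^2-m^2$, $j=0,1,2$, with some $\Delta>0$. The second difference of these numbers determines $\Delta$, the first difference then determines $\nu_0$, and $\kappa_0$ determines $m$. So \eqref{N1} fails for at most countably many $m$.

For a fixed zero $\kappa>0$, the quantity in \eqref{N2} equals
\[
1+\frac13\int\frac{k^2\hat\rho^2\,dk}{(k^2+m^2)(k^2-\kappa^2)} .
\]
It is real analytic in $m>0$ and tends to $1$ as $m\to\infty$. Hence it has at most countably many zeros, and part i) follows.

\medskip\noindent
{\bf A periodic solution.} The construction is a massive analogue of the radiationless motions of a charged shell found by Schott \cite{Sch} and by Bohm and Weinstein \cite{BW}. Let $\nu=2m$, let $\rho_0\in C_0^\infty(\R^3)$ be real and radial, and put
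\[
\hat\rho=A\hat\rho_1,\qquad\hat\rho_1=\frac{\sin(\pi\om/\nu)}\om\,\hat\rho_0,\qquad A>0 .
\]
By finite propagation speed, $\rho\in C_0^\infty$. Moreover, $|\hat\rho_1/(\om-n\nu)|\le C|\hat\rho_0|$ uniformly in $n\in\Z$.

Let $q(t)=r(\cos\nu t,\sin\nu t,0)$ with $0<r<1/\nu$, and write $k=(k_\perp\cos\phi,k_\perp\sin\phi,k_3)$. The Jacobi--Anger expansion of $e^{-ikq(t)}$ shows that
\[
u(k,t)=-\sum_{n\in\Z}\frac{\hat\rho}{\om-n\nu}\,(-i)^nJ_n(rk_\perp)e^{in(\phi-\nu t)}
\]
is a periodic $L^2$ solution of the first equation in \eqref{usys}. The force on the particle is $-\nabla U(q(t),t)$, where $U(x,t)=\Re\int\om^{-1}\hat\rho\,e^{ikx}u\,dk$. The function $U$ is even in $x_3$, and at $x=(s\cos\theta,s\sin\theta,0)$ it equals
\[
-\sum_{n\in\Z}\cos n(\theta-\nu t)\int\frac{\hat\rho^2J_n(sk_\perp)J_n(rk_\perp)}{\om(\om-n\nu)}\,dk .
\]
All these series may be differentiated termwise, since $\hat\rho_0$ decays rapidly. So the force is radial and equals $A^2f_1(r)\,q(t)/r$, where
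\[
f_1(r)=\sum_{n\in\Z}\int\frac{\hat\rho_1^2\,k_\perp(J_nJ_n')(rk_\perp)}{\om(\om-n\nu)}\,dk
=\frac{r\nu^2}2\int\frac{k_\perp^2\hat\rho_1^2\,dk}{\om^2(\om^2-\nu^2)}+\cO(r^2),\qquad r\to0 .
\]
Here we used $J_0J_0'(s)=-s/2+\cO(s^2)$, $J_{\pm1}J_{\pm1}'(s)=s/4+\cO(s^2)$ and $\sum_{|n|\ge2}|J_nJ_n'(s)|=\cO(s^2)$.

The function $\sin^2(\pi\om/\nu)/(\om^4(\om^2-\nu^2))$ is bounded, continuous, and negative at $k=0$. Take $\hat\rho_0(k)=\hat\rho_*(Lk)$ with a fixed nonzero real radial $\rho_*\in C_0^\infty$. By dominated convergence, the last integral is negative for large $L$. Fix such an $L$, and then a small $r$ with $f_1(r)<0$. The remaining equation of motion reads
\[
A^2f_1(r)=-\frac{\nu^2r}{\sqrt{1-\nu^2r^2}} ,
\]
and it has a solution $A>0$. This proves part ii).\qed

\end{document}
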